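\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\DeclareMathOperator{\Var}{Var}
\newcommand{\eps}{\varepsilon}
\def\PP{\mathbb{P}}
\def\EE{\mathbb{E}}
\def\RR{\mathbb{R}}
\def\ZZ{\mathbb{Z}}
\def\cA{\mathcal{A}}
\def\cB{\mathcal{B}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cF{\mathcal{F}}
\def\cG{\mathcal{G}}
\def\cI{\mathcal{I}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}

\begin{document}

\title{Absence of coexistence for first passage competition\\ with unequal rates in every dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let two infections spread on $\ZZ^d$, $d\geq 2$, at different rates, according to the Richardson model. We prove that almost surely one of them reaches only finitely many sites. This was conjectured by H\"aggstr\"om and Pemantle. It was known outside an unspecified countable set of ratios of the rates and, since a recent work of Amir, Elboim and Kozma, in the plane. We also prove that the duration of the competition has a stretched exponential tail, and we treat any finite number of infections.
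\end{abstract}

\noindent
{\it AMS subject classifications:} Primary 60K35; secondary 82B43.

\noindent
{\it Keywords:} First passage percolation, Richardson model, coexistence, lower deviations.

\section{Introduction}

Drop two kinds of bacteria on two sites of $\ZZ^d$ and let them grow. Each colony invades the empty sites next to it at its own rate, and never gives a site back (see section \ref{sec:model} for the definition). A colony stops when the other one has encircled it. Can both grow forever? H\"aggstr\"om and Pemantle \cite{HP98} introduced this model and showed that they can, in the plane, if the rates are equal. Garet and Marchand \cite{GM05} and Hoffman \cite{Hof} extended this to all dimensions. For unequal rates, H\"aggstr\"om and Pemantle conjectured that coexistence has probability zero. They proved it in \cite{HP00} for all but countably many ratios of the rates, by an argument which identifies no particular ratio. Garet and Marchand \cite{GM08} showed that the two colonies cannot both have positive density. Recently, Amir, Elboim and Kozma \cite{AEK} settled the case of $\ZZ^2$, using the strict convexity of the planar limit shape, which is the subject of \cite{OAI}.

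We prove the conjecture in every dimension. The obstacle is one that also appears in the work of Rossignol and Th\'eret \cite{RT} on maximal flows, which was our starting point. There, the limit and the rate function for lower deviations are infima over the orientation of a cutset, that is, of a dual path. Gluing gives a weak triangle inequality for these costs, but it does not show that a change of orientation has a price. In the competition model, this leaves open the possibility that the slow colony converges on the fast one from several directions, and keeps it forever at the bottom of a moving pit.

Our proof has two parts. We first study lower deviations of passage times at the scale of their fluctuations, and deduce that a change of orientation has a price. The estimate is only logarithmic, but it can be summed over scales. We then show that a surviving line of descent of the fast colony meets many sites where the slow front has no pit at any large scale. Each of these sites gives the fast colony a chance, bounded from below, to break out and encircle the slow one.

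Section \ref{sec:notations} contains the definitions, the known results that we use and the statements. Sections \ref{sec:fluct} and \ref{sec:convex} prove the auxiliary estimate on first passage percolation. Section \ref{sec:compet} is devoted to the competition, and can be read directly after section \ref{sec:notations}.

\section{Notations, background and main results}
\label{sec:notations}

\subsection{First passage percolation}

Let $d\geq2$. We write $|x|$ for the $\ell^1$ norm of $x\in\RR^d$, and $[x]$ for its coordinatewise integer part. The edges of $\ZZ^d$ carry independent exponential weights $t(e)$ of mean $1$. For a self-avoiding path $\pi$, we denote by $T(\pi)$ the sum of its weights, and by $\Delta\pi$ its last vertex minus its first one. The passage time $T(x,y)$ is the minimum of $T(\pi)$ over the paths from $x$ to $y$. Almost surely, it is reached by a unique path, the geodesic. The time constant $\mu(x)=\lim_n\EE\,T(0,[nx])/n$ is a norm, and $\EE\, T(0,x)\geq\mu(x)$ on $\ZZ^d$. We put
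$$\hat x=x/\mu(x),\qquad B(z,r)=\{x\in\ZZ^d:\mu(x-z)\leq r\}.$$
The letters $c,C$ denote positive constants which may change from line to line. They depend only on $d$, except in section \ref{sec:compet} and in Theorem \ref{thm:main}.

\subsection{The Richardson model}
\label{sec:model}

There are finitely many types, and type $i$ has a rate $\lambda_i>0$. At time $0$, a finite non-empty set $\Xi_0$ of sites is infected, each with some type. An empty site acquires type $i$ at rate $\lambda_i$ times the number of its neighbours of type $i$, and keeps it forever. We choose the unit of time so that the smallest rate is $1$. The types of rate $1$, and their sites, are called \emph{slow}. The others are called \emph{fast}, and $\lambda_-\leq\lambda_+$ are the smallest and the largest fast rates.

This Markov process can be built from two families of weights $t$ and $t'$. When a site acquires type $i$, it transmits it through each edge $e$ leading to an empty site, unless that site is infected in the meantime. The delay is $t(e)$ if $i$ is slow and $t'(e)/\lambda_i$ if $i$ is fast. Since each edge is used at most once, we obtain the same law with $t'=t$ (\emph{common weights}) and with $t'$ an independent copy of $t$ (\emph{independent weights}).

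Let $\tau(x)$ be the infection time of $x$, and $T_0(x)=\min_{o\in\Xi_0}T(o,x)$. Each site receives its type along a self-avoiding path from $\Xi_0$, its \emph{line of descent}. With common weights,
\begin{equation}
\label{eq:tau}
\tau(x)\leq T_0(x)\leq\lambda_+\tau(x)\ \text{ for all }x,\qquad \tau(x)=T_0(x)\ \text{ if $x$ is slow.}
\end{equation}
The first inequality holds because every rate is at least $1$. The other statements follow by summing the weights along the line of descent.

\subsection{Background}

We collect the known results used below. The concentration inequality of \cite{DHS}, which improves that of \cite{Kes}, and the rate of convergence of \cite{Ale} give the following.

\begin{thm}
\label{thm:conc}
For all $x\in\ZZ^d\smallsetminus\{0\}$ and $s\geq0$,
$$\PP\Big[|T(0,x)-\mu(x)|\geq\sqrt{|x|}\,\big(C\log(2|x|)+s\big)\Big]\leq Ce^{-cs}.$$
\end{thm}

Moreover, by Chernoff's inequality and a union bound,
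\begin{equation}
\label{eq:paths}
\PP\big[\text{some path $\pi$ from $0$ with $m$ edges has }T(\pi)\notin[cm,Cm]\big]\leq 2e^{-m}.
\end{equation}

The next statement is obtained by taking for $V$ the value at time $1$ of F\"ollmer's drift, and applying Proposition 1 and Theorem 2 of \cite{Leh}.

\begin{thm}
\label{thm:follmer}
Let $E$ be a Borel subset of a Euclidean space, with standard Gaussian measure $e^{-h}>0$. There is a pair of random vectors $(G,V)$ such that $G$ is standard Gaussian, $G+V\in E$ almost surely, $\EE\|V\|_2^2\leq2h$, and for all $\alpha\in\RR$ the relative entropy of the law of $G+\alpha V$ with respect to that of $G$ is at most $\alpha^2h$.
\end{thm}

We shall also use the following classical facts.
\begin{itemize}
\item Linear images and conditional laws of a log-concave density are log-concave. A log-concave density on $\RR$ with variance $\sigma^2$ is bounded by $1/\sigma$ (see \cite{LV}). Its differential entropy therefore lies between $\log\sigma$ and $\log\sigma+\frac12\log(2\pi e)$.
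\item (FKG inequality, see \cite{KR}.) If a density on $\RR^n$ satisfies $g(x\wedge y)g(x\vee y)\geq g(x)g(y)$, then decreasing events are positively correlated.
\item (BK inequality, see \cite{BK,AGH}.) For finitely many independent weights, the probability that several events are witnessed by disjoint sets of edges is at most the product of their probabilities.
\item (Hobby--Rice theorem \cite{HR}.) If $g:[0,1]\to\RR^d$ is integrable, one can cut $[0,1]$ at $d$ points at most, and sort the resulting intervals into two groups on which $g$ has the same integral.
\item (Pl\"unnecke--Ruzsa inequality, see \cite{TV}.) If $U\subset\ZZ^d$ is finite and $|U+U|\leq K|U|$, then $|kU-kU|\leq K^{2k}|U|$. Here and below, $kU$ is the sum of $k$ copies of the set $U$.
\end{itemize}

\subsection{Main results}

\begin{thm}[Absence of coexistence]
\label{thm:main}
Let $d\geq2$. There are constants $c,C>0$, depending on $d$, on the rates and on the initial configuration, such that for all $s\geq0$,
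$$\PP\big[\text{a slow site and a fast site are both infected after time }s\big]\leq C\exp(-s^c).$$
In particular, in the two-type model with unequal rates, almost surely one of the types infects only finitely many sites.
\end{thm}

\begin{cor}
\label{cor:multi}
Let $d\geq 2$. For any finite number of types, almost surely all the types which infect infinitely many sites have the same rate.
\end{cor}

Together with \cite{HP98,GM05,Hof}, this shows that two types started from two neighbouring sites coexist with positive probability if and only if their rates are equal. The auxiliary estimate that we need is the following. We know of no published reference for it, so we give a complete proof.

\begin{prop}
\label{prop:modulus}
Let $v,v'\in\RR^d\smallsetminus\{0\}$ and $0<\delta\leq1/4$. If $\mu(v)+\mu(v'-v)\leq\mu(v')+\delta\mu(v)$, then
$$\mu(\hat v-\hat v')\leq C\big(\log(1/\delta)\big)^{-c}.$$
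\end{prop}

\subsection{Comments on the hypotheses and on the methods}

Theorem \ref{thm:main} fails for $d=1$, where each type can take a half-line. It also fails for infinite initial configurations, such as two distant half-spaces. No assumption is made on the limit shape. We have not tried to optimise the exponents.

Several ideas come from earlier work. That a fast type with a sufficient lead encircles the slow one is a key step of \cite{HP00}. Summing changes of direction over scales is Newman's argument \cite{New}. Cutting a path into pieces whose sum is a given fraction of its displacement is Burago's device \cite{Bur}, and is close to the method of \cite{Ale}. Independent parallel trials, and the use of the BK inequality to count abnormally fast pieces of a path, appear in the proof of planar differentiability in \cite{OAI}. Lemma \ref{lem:extra} is in the spirit of the small deviation inequality of \cite{PV}, and the averaging in Lemma \ref{lem:abnormal} follows that of \cite{GRR}.

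\section{A lower bound for the fluctuations}
\label{sec:fluct}

This section is devoted to the following preliminary estimate.

\begin{prop}
\label{prop:fluct}
There is $\chi\in(0,1/2]$ such that $\EE|T(0,x)-r|\geq c|x|^\chi$ for all $x\in\ZZ^d$ and $r\in\RR$.
\end{prop}

Since $T(0,x)$ is not constant for $x\neq0$, we may suppose that $n=|x|$ is large. We shall freeze everything except a block of weights on the geodesic. We show that, on average, the remaining variance is multiplied by a constant factor when the length of the block is tripled.

\subsection{Conditioning on the geodesic}

Let $\gamma=(\gamma_0,\dots,\gamma_N)$ be a path from $0$ to $x$, so that $N\geq n$, and let $X=(X_1,\dots,X_N)$ be its weights. For $a<b$, let $c_{ab}$ be the infimum of the passage times of the paths from $\gamma_a$ to $\gamma_b$ which use no edge of $\gamma$. We call \emph{constraint $(a,b)$} the inequality $X_{a+1}+\dots+X_b\leq c_{ab}$. Let $\cP_m\subset(0,\infty)^N$ be the convex set defined by the constraints with $a\geq m$. Decompose a competing path into its excursions away from $\gamma$. This shows that $X\in\cP_m$ if and only if $(\gamma_m,\dots,\gamma_N)$ is a geodesic in the lattice deprived of the first $m$ edges of $\gamma$.

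Let $\Pi$ be the product exponential measure. The weights outside $\gamma$ being fixed, we define for $a\leq b\leq n$
$$Z(a,b)=\Pi(\cP_a\mid X_1,\dots,X_b),\qquad h(a,b)=\log\frac{Z(a,b)}{Z(0,b)}.$$
Notice that $Z(a,b)$ does not depend on $X_1,\dots,X_a$. Unless stated otherwise, $\gamma$ is now the geodesic, and $\cG$ is the $\sigma$-field generated by $\gamma$ and the weights outside $\gamma$. Given $\cG$, the law of $X$ is $\Pi(\,\cdot\mid\cP_0)$, which is log-concave.

\begin{lem}
\label{lem:h}
The variable $h(a,b)$ is non-negative and non-decreasing in $a$. For $a\leq b\leq b'\leq n$,
$$\EE\exp\big(h(a,b')-h(a,b)\big)\leq1\qquad\text{and}\qquad\EE\, h(a,b)\leq d\log(2n+1).$$
\end{lem}

\begin{proof}
The first assertion is clear. Given $\cG$, the density of $(X_1,\dots,X_{b'})$ with respect to $\Pi$ is $Z(0,b')/Z(0,0)$, and $Z(a,\cdot)$ is a $\Pi$-martingale. This gives the first inequality. By Jensen's inequality, it remains to prove that $\EE\exp h(a,a)\leq(2a+1)^d$. Summing over deterministic paths, we have
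$$\EE\exp h(a,a)=\sum_\gamma\EE\big[Z(a,a)\mathbf 1_{Z(0,a)>0}\big]=\sum_\gamma\PP\big[X\in\cP_a,\ Z(0,a)>0\big].$$
If $Z(0,a)>0$, then $(\gamma_0,\dots,\gamma_a)$ is a geodesic, whatever the values of $X_{a+1},\dots,X_N$. Indeed, a faster path, stopped at its first visit to $\{\gamma_a,\dots,\gamma_N\}$, would use none of these weights, and would prevent $\gamma$ from being a geodesic for any choice of them. If moreover $X\in\cP_a$, the rest of $\gamma$ is the geodesic from $\gamma_a$ to $x$ which avoids the first $a$ edges. So, almost surely, at most one path $\gamma$ is counted for each value of $\gamma_a$.
\end{proof}

For a non-empty $I\subset\{1,\dots,n\}$, let $S_I=\sum_{j\in I}X_j$ and
$$v(I)=\EE\log\Var\big(S_I\mid\cG,\ (X_j)_{j\notin I}\big).$$
One may replace $S_I$ by $T(0,x)$ in this formula. By Jensen's inequality, $v$ is thus non-decreasing in $I$, and at most $\EE\log\Var(T(0,x)\mid\cG)<\infty$. Given everything else, $X_j$ is an exponential variable conditioned to lie below a threshold, and this threshold exceeds its actual value. Its conditional variance is therefore at least $c\min(1,X_j)^2$. Since $\EE\,t(e)^{-1/2}<\infty$, a union bound over the paths with $n$ edges gives
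\begin{equation}
\label{eq:single}
\sum_{j\leq n}v(\{j\})^-\leq Cn+2\,\EE\sum_{j\leq n}\log^+(1/X_j)\leq Cn.
\end{equation}
In particular $v$ is finite.

\subsection{Technical lemma}

Let $1\leq k\leq m\leq n-3k$. Consider the three consecutive blocks of integers $I=(m,m+k]$, $I'=I+k$ and $I''=I+2k$. Put $m'=m+2k$ and
$$D_1=h(m-k,m)-h(m-k,m'),\qquad D_2=h(m+k,m')-h(m-k,m')\geq0.$$

\begin{lem}
\label{lem:triple}
We have $2v(I\cup I'\cup I'')-v(I)-v(I'')\geq c\exp\big(-2\,\EE[D_1+2D_2]\big)$.
\end{lem}

\begin{proof}
Let $\cF$ be generated by $\cG$ and by the $X_j$ with $j\leq m$ or $j\in I'$. We call $(X_j)_{j>m'}$ the \emph{future}. Let $\cI$ be the conditional mutual information between $(X_j)_{j\in I}$ and the future, given $\cF$.

\emph{Step 1: we bound $\cI$.} Fix $\cG$ and $X_1,\dots,X_{m'}$. The constraints $(a,b)$ with $b>m'$ define three events for the future: $\cA$ for $a\geq m+k$, $\cB$ for $m\leq a<m+k$, and $\cC$ for $a<m$. The event $\cA$ does not depend on $(X_j)_{j\in I}$. The event $\cC=\cC(S_I)$ depends on them only through $S_I$, and decreases with $S_I$. Let
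$$Z=Z(0,m')=\Pi(\cA\cap\cB\cap\cC),\qquad Z^*=\Pi(\cA\cap\cC),\qquad \widetilde Z=Z(m+k,m')\,e^{-h(m-k,m)}.$$
Then $\widetilde Z$ is $\cF$-measurable and $\log(Z/\widetilde Z)=D_1-D_2$.

Take the partial sums of the future as coordinates. The set $\cA$, with the conditions $X_j>0$, is defined by bounds on these coordinates and on their differences. It is therefore stable under $\wedge$ and $\vee$, and $\Pi(\,\cdot\mid\cA)$ satisfies the FKG condition. The events $\cB$ and $\cC$ are decreasing in these coordinates. Hence
$$1\leq\frac{Z^*}{Z}\leq\frac{\Pi(\cA)}{\Pi(\cA\cap\cB)}=\frac{Z(m+k,m')}{Z(m,m')}\leq e^{D_2}.$$

For $j\in\ZZ$, let $E_j$ be the union of the sets $\cA\cap\cC(s)$ whose $\Pi$-measure is at most $e^j\widetilde Z$. These sets are nested, so $\Pi(E_j)\leq e^j\widetilde Z$. Thus
$$g=\frac13\sum_{j\in\ZZ}e^{-|j|}\frac{\mathbf 1_{E_j}}{e^j\widetilde Z}$$
is an $\cF$-measurable sub-probability density for the future. The true conditional density of the future equals $1/Z$ on its support, so $\cI\leq\EE\log(1/(Zg))$. The future belongs to $E_j$ for $j=\lceil\log(Z^*/\widetilde Z)\rceil$. This index satisfies $|j|\leq1+|D_1|+D_2$ and $\log(e^j\widetilde Z/Z)\leq1+D_2$. Finally, $\EE\,e^{-D_1}\leq1$ by Lemma \ref{lem:h}, so that $\EE|D_1|\leq\EE D_1+2$. We obtain
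$$\cI\leq6+\EE[D_1+2D_2].$$

Let $w=\EE\log\Var(S_I\mid\cF)$. Revealing the future lowers the conditional differential entropy of $S_I$ by at most $\cI$. All the laws involved are log-concave, so
\begin{equation}
\label{eq:w}
w\leq v(I)+2\cI+\log(2\pi e).
\end{equation}

\emph{Step 2: we add two blocks.} Condition on $\cG$ and on the $X_j$, $j\notin I\cup I''$. Let $\sigma_1,\sigma_2,\sigma$ be the standard deviations of $S_I$, $S_{I''}$ and $S_I+S_{I''}$. Let $r_1,r_2$ be the correlations of this sum with $S_I$ and with $S_{I''}$. Let $\sigma_0^2$ be the mean of the variance of $S_I$ given, in addition, $(X_j)_{j\in I''}$. Then $\sigma_0\leq\sigma_1$, and linear regression gives $\sigma_0^2\leq\sigma^2(1-r_2^2)$. By Jensen's inequality,
$$v(I)\leq\EE\log\sigma_0^2\leq v(I\cup I'')-\EE\,r_2^2,\qquad \EE\log\sigma_1^2\leq w,$$
and likewise $v(I'')\leq v(I\cup I'')-\EE\,r_1^2$. Now $\sigma=r_1\sigma_1+r_2\sigma_2$ and $\sigma_2\leq\sigma_1+\sigma$, so
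$$\max(|r_1|,|r_2|)\geq\frac{\sigma}{2\sigma_1+\sigma}\geq\frac{\sigma_0}{3\sigma_1}.$$
Therefore $2v(I\cup I'')-v(I)-v(I'')\geq\frac19\EE[\sigma_0^2/\sigma_1^2]\geq\frac19e^{v(I)-w}$. We conclude with (\ref{eq:w}) and the monotonicity of $v$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fluct}}

Let $K=\lfloor\log_3\sqrt n\rfloor$, and let $M_K$ be uniform on the integers of $[n/4,n/2]$. For $j=K-1,\dots,0$, let $M_j$ be $M_{j+1}$ or $M_{j+1}+2\cdot3^j$, according to a fair coin. These choices are independent of the weights. Let $v_j$ be the mean of $v((M_j,M_j+3^j])$, and $H(k)=\EE\,h(M_K,M_K+k)$.

The laws of $M_{j+1}\pm3^j$ are within $C/\sqrt n$ of that of $M_K$ in total variation. By Lemmas \ref{lem:h} and \ref{lem:triple} and Jensen's inequality,
$$v_{j+1}-v_j\geq c\exp\big(-6\,[H(3^j)-H(3^{j+1})]\big).$$
The sum of the brackets over $j<K$ is at most $d\log(2n+1)\leq CK$. By convexity, $v_K-v_0\geq cK$. Moreover $v_0\geq-C$ by (\ref{eq:single}), since $M_0$ takes each value with probability at most $5/n$. Given $\cG$, the density of $T(0,x)$ is bounded by the inverse of its standard deviation. Hence
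$$\EE|T(0,x)-r|\geq\tfrac14\,\EE\sqrt{\Var(T(0,x)\mid\cG)}\geq\tfrac14e^{v_K/2}\geq cn^{\chi}$$
for some $\chi>0$. \qed

\section{Lower deviations and the triangle inequality}
\label{sec:convex}

We now prove Proposition \ref{prop:modulus}. Suppose that the unit sphere of $\mu$ has an almost flat piece. A path which travels towards one end of this piece can then move sideways at little cost, and choose among many independent corridors. This forbids lower deviations, so passage times are almost deterministic. In that situation, the set of displacements which can be made with a given excess time grows only linearly with this excess. This will contradict Theorem \ref{thm:conc}.

\subsection{The construction}

Fix an integer $\Lambda\geq2(2d+1)/\chi$, and put $p=2\Lambda$ and $\beta=\chi/(24\Lambda)$. Let $\ell$ be a supporting linear form: $\ell\leq\mu$, with equality at some non-zero vector. Let $f=\mu-\ell$ and
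$$\cK(\delta)=\{x\in\RR^d:\ell(x)=1,\ f(x)\leq\delta\}.$$
Let $w(\delta)$ be the length of the projection of $\cK(\delta)$ on a coordinate axis. We shall prove that there is $\theta_0>0$ such that, for all large $N$, all $\ell$ and all axes,
\begin{equation}
\label{eq:goal}
w(1/N)\leq\max\big(1/\log N,\ (1-\theta_0)\,w(N^{-\beta/8})\big).
\end{equation}
By iteration, (\ref{eq:goal}) shows that $\cK(\delta)$ has diameter at most $C(\log(1/\delta))^{-c}$ for $\delta\leq1/2$. Proposition \ref{prop:modulus} follows. Indeed, if $\ell(v')=\mu(v')$, its hypothesis reads $f(v)+f(v'-v)\leq\delta\mu(v)$. So $\hat v'$ and $v/\ell(v)$ belong to $\cK(2\delta)$, and $v/\ell(v)$ is within $2\delta$ of $\hat v$.

Suppose that (\ref{eq:goal}) fails for every $\theta_0$. Then, along a sequence $N\to\infty$, there are a form $\ell$, an axis and a number $\theta\geq1/\log N$, all depending on $N$, such that
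$$\theta\to0,\qquad w(1/N)\geq1/\log N,\qquad w(N^{-\beta/8})\leq(1+\theta)\,w(1/N).$$
All limits in this section are taken along this sequence. We put $L=(\log N)^2$ and $A=N^{\beta/4}$.

\paragraph{Two norms.}
Let $u_1,u_2\in\cK(1/N)$ project on the two ends of the projection of $\cK(1/N)$. Let $\ell_1$ be the linear combination of $\ell$ and of the chosen coordinate such that $\ell_1(u_1)=0$ and $\ell_1(u_2)=1$, and let $\ell_2=\ell-\ell_1$. For $i\in\{1,2\}$ we write $i'=3-i$. Then $\ell_i(u_i)=0$, $\ell_{i'}(u_i)=1$, $|\ell_i(x)|\leq C|x|\log N$, and $\ell_i\geq-\theta$ on $\cK(N^{-\beta/8})$. Define
$$\|x\|_i=|x|+|\ell_i(x)|/\theta .$$
We have $\|x\|_i\leq CL|x|$ and $|\ell_{i'}(x)|\leq C\|x\|_i$.

If $f(x)\leq N^{-\beta/8}\ell(x)$, then $\ell_i(x)\geq-\theta\ell(x)$. Otherwise, $|x|\leq CN^{\beta/8}f(x)$. Since $|x|\leq C(\ell(x)+f(x))$, there is a constant $C_0$ such that, for $N$ large and all $x$,
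\begin{equation}
\label{eq:norm}
\|x\|_i\leq C_0\ell(x)+\ell_i(x)/\theta+Af(x).
\end{equation}

\paragraph{Excess times.}
Let $R(\pi)=T(\pi)-\ell(\Delta\pi)$ and $R(z,z')=T(z,z')-\ell(z'-z)$. For $x\in\ZZ^d$, let
$$a(x)=\big(\EE[(R(0,x)^+)^p]\big)^{1/p}.$$
The function $a$ is subadditive. Since $\EE R(0,x)\geq0$, we have $a(x)\geq\frac12\EE|R(0,x)|$. Proposition \ref{prop:fluct} and Theorem \ref{thm:conc} give
\begin{equation}
\label{eq:a}
c|x|^\chi\leq a(x)\leq f(x)+C|x|^{2/3}.
\end{equation}

Let $\Gamma_i$ be the geodesic from $0$ to $[Nu_i]$, and $Q=[-N^2,N^2]^d\cap\ZZ^d$. Let $\Omega$ be the event that $|T(z,z')-\mu(z'-z)|\leq L\sqrt{|z'-z|}$ for all $z,z'\in Q$, and that $\Gamma_1$ and $\Gamma_2$ have at most $CN$ edges. By Theorem \ref{thm:conc} and (\ref{eq:paths}), $\PP[\Omega]\to1$. On $\Omega$, the geodesics from $0$ to the sites at distance $O(N)$ stay in $Q$, and $R(\Gamma_i)\leq CL\sqrt N$.

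On $\Omega$, a path $\pi$ in $Q$ with $\Delta\pi=x$ satisfies $f(x)\leq R(\pi)+L\sqrt{|x|}$. We insert this in (\ref{eq:norm}) and use $2AL\sqrt{|x|}\leq\|x\|_i+A^2L^2$. This gives
\begin{equation}
\label{eq:star}
\|\Delta\pi\|_i\leq\psi_i(\Delta\pi)+2A\,R(\pi)+A^2L^2,
\end{equation}
where $\psi_i=2C_0\ell+2\ell_i/\theta$ is linear and $|\psi_i(x)|\leq C\|x\|_i$. The first two terms on the right are additive when paths are concatenated.

\paragraph{The length attached to an excess.}
For $y>0$, let
$$P_i(y)=\mathbf 1_\Omega\,\max\sum_k\big(R(\pi_k)-y\big),\qquad \rho_i(y)=\max\{\ell_i(x):x\in\ZZ^d,\ a(x)\leq y\}.$$
The first maximum is over all families, possibly empty, of edge-disjoint subpaths of $\Gamma_i$. We define
\begin{gather*}
n(y)=\min_{i=1,2}\ \min\Big(\rho_i(y),\frac{Ny}{\EE P_i(y)}\Big),\qquad U^i(y)=\{x\in\ZZ^d:a(x)\leq y,\ \|x\|_i\leq n(y)\},\\
\Phi(y)=n(y)\,|U^1(y)|\,|U^2(y)|.
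\end{gather*}
A \emph{level} is a power of two $y\geq y_*$, where $y_*$ is a fixed power of two such that $a\leq y_*$ on the neighbours of $0$. Since $\rho_i(2y)\geq2\rho_i(y)$ and $P_i$ is non-increasing,
$$n(2y)\geq2n(y)\qquad\text{and}\qquad U^i(y)+U^i(y)\subset U^i(2y).$$
From (\ref{eq:a}) and $P_i\leq CN$, we obtain for all levels
\begin{equation}
\label{eq:upper}
c\leq n(y)\leq Cy^{1/\chi}\log N,\qquad c\leq\Phi(y)\leq Cy^{\Lambda/2}\log N.
\end{equation}
We claim that
\begin{equation}
\label{eq:lower}
cy^{3/2}\leq n(y)\leq\sqrt N\quad\text{and}\quad\Phi(y)\geq cy^{2d+3/2}\qquad\text{if }N^\beta\leq y\leq N^{\chi/3}.
\end{equation}
Indeed, (\ref{eq:a}) applied to $[cy^{3/2}u_{i'}]$ gives $\rho_i(y)\geq cy^{3/2}$. Next, a family of $m$ subpaths of $\Gamma_i$ leaves $m+1$ gaps. On $\Omega$, a gap with displacement $x$ has $-R\leq L\sqrt{|x|}\leq y+L^2|x|/y$. So
$$P_i(y)\leq CL\sqrt N+y+CNL^2/y\leq N/\sqrt y.$$
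This proves the lower bound on $n(y)$. It implies that $U^i(y)$ contains all the sites with $|x|\leq cy$, and (\ref{eq:lower}) follows.

We call a level $y\in[N^\beta,N^{\chi/3}]$ \emph{regular} if $\Phi(y')\geq(y'/y)^\Lambda\Phi(y)$ for all levels $y'\leq y$. The three factors of $\Phi$ are non-decreasing, so each of them then satisfies the same inequality.

In sections \ref{sec:dev} to \ref{sec:growth}, $y$ is a regular level and $n=n(y)$. We write $\|\cdot\|$ for $\|\cdot\|_i$. The auxiliary parameters are fixed before $N$ goes to infinity, and all the estimates are uniform in $y$ and $i$. Notice that $Ay+A^2L^2=o(n)$.

\subsection{Lower deviations}
\label{sec:dev}

\begin{lem}
\label{lem:nogain}
For every $k\geq1$, $\PP[R(0,x)\leq-a(x)-y]\to0$ uniformly over $\|x\|\leq kn$.
\end{lem}

\begin{proof}
Put $Y=a(x)+y$, and suppose that the probability exceeds $2\eta>0$ along a subsequence. On $\Omega\cap\{R(0,x)\leq-Y\}$, cut the geodesic at any vertex $z$ and apply (\ref{eq:star}) to both parts. This gives $\|z\|+\|x-z\|\leq Ckn$. So, with probability at least $\eta$, the slab $\{|\ell_i|\leq Ck\theta n\}$ contains a path from $0$ to $x$ with $R\leq-Y$.

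Fix $m$ with $(1-\eta)^m\leq1/16$, and a negative power of two $\delta\leq1/(8m)$. By regularity there is a site $z$ with $a(z)\leq\delta y$ and $\ell_i(z)\geq n(\delta y)\geq\delta^\Lambda n$. Since $\theta\to0$, the translates of the slab by $0,z,\dots,mz$ are disjoint for $N$ large. Thus $Z=\min_{0\leq j\leq m}R(jz,jz+x)$ is at most $-Y$ with probability at least $15/16$. As $Z\leq R(0,x)^+$, the Cauchy--Schwarz inequality gives $\EE Z\leq-\frac{15}{16}Y+\frac14a(x)\leq-Y/2$. But
$$R(0,x+mz)\leq Z+\sum_{j=0}^{m-1}\Big(R\big(jz,(j+1)z\big)^++R\big(x+jz,x+(j+1)z\big)^+\Big).$$
Hence $0\leq\EE R(0,x+mz)\leq-Y/2+2m\delta y<0$, which is absurd.
\end{proof}

The next lemma shows that any fluctuation could be amplified into such a deviation.

\begin{lem}
\label{lem:extra}
For every $k\geq1$ and $\eps\in(0,1)$, $\PP[R(0,x)\leq a(x)-\eps(a(x)+y)]\to0$ uniformly over $\|x\|\leq kn$.
\end{lem}

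\begin{proof}
Write $R=R(0,x)$, $a=a(x)$, $Y=a+y$ and $r=a-\eps Y$. Suppose that $\PP[R\leq r]\geq3\eta>0$ along a subsequence. Represent the weights in $Q$ as $t(e)=\frac12\|g_e\|_2^2$, where the $g_e$ are independent standard Gaussian vectors of $\RR^2$. Let $H(g)$ be the minimum of $R(\pi)$ over the paths from $0$ to $x$ in $Q$. Then $H\geq R$, with equality on $\Omega$, so $\PP[H\leq r]\geq2\eta$. Using three times the path which is optimal for $g$, we get for $\alpha\geq0$
\begin{equation}
\label{eq:semi}
H(g-\alpha v)+\alpha H(g+v)\leq(1+\alpha)H(g)+\tfrac12\alpha(1+\alpha)\|v\|_2^2.
\end{equation}

Fix $K>0$. We claim that for $N$ large,
\begin{equation}
\label{eq:tail}
\PP[H\geq r+sY]\leq e^{-Ks^2}+e^{-L}\qquad\text{for all }s\geq\eps/2.
\end{equation}
If this fails for some $s$, apply Theorem \ref{thm:follmer} to $E=\{H\geq r+sY\}$, for which $h\leq\min(Ks^2,L)$. Take $\alpha=3/s\leq6/\eps$. With probability at least $\eta$, we have $H(G)\leq r$ and $\|V\|_2^2\leq2L/\eta$. In that case, (\ref{eq:semi}) gives
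$$H(G-\alpha V)\leq r-3Y+O(L)\leq-Y.$$
The law of $G-\alpha V$ has relative entropy at most $9K$. The entropy inequality therefore gives $\eta\log(1/\PP[H\leq-Y])\leq9K+\log2$. This contradicts Lemma \ref{lem:nogain}, and proves (\ref{eq:tail}).

We integrate (\ref{eq:tail}) over $s\leq N^2$. The range $s>N^2$ is negligible, since $T(0,x)$ is at most a sum of $N$ exponential variables. As $K$ is arbitrary, the $L^p$ norm of $(R-a+\eps Y/2)^+$ is $o(Y)$. Consequently,
$$0\leq\EE R\leq a-\eps Y/2+o(Y)\qquad\text{and}\qquad a\leq(a-\eps Y/2)^++o(Y).$$
Together, these give $a\leq a-\eps Y/2+o(Y)$, which is absurd.
\end{proof}

\subsection{Gluing and cutting paths}

Define $J$ by $2^{-J}y=y_*$. Put $U_j=U^i(2^{-j}y)$ for $0\leq j\leq J$, and $U_{J+1}=\{0\}$. These sets contain $0$ and satisfy $U_{j+1}+U_{j+1}\subset U_j$. By regularity, and since $|U_J|\leq C$, we have $|U_j|\geq c\,2^{-\Lambda j}|U_0|$ for all $j\leq J+1$. Let $\cD=U_1-U_1$. Since $|U_1+U_1|\leq2^\Lambda|U_1|$, the Pl\"unnecke--Ruzsa inequality gives
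\begin{equation}
\label{eq:PR}
|k\cD|\leq2^{2k\Lambda}|U_1|.
\end{equation}
The elements of $k\cD$ have norm at most $kn$. For $N$ large, $\cD$ contains any given finite set.

Given $\eps\in(0,1)$ and an integer $q\geq4$, we say that a path $\pi$ is \emph{abnormal} if
$$R(\pi)<\min\big(y,a(\Delta\pi+w)\big)-\eps y\qquad\text{for all }w\in U_{q-2}.$$
In particular, a path which is not abnormal has $R(\pi)\geq-\eps y$.

\begin{lem}
\label{lem:abnormal}
Fix an integer $k\geq1$ and $\eps,\eta\in(0,1)$. If $q$ is large enough, then for $N$ large and every site $x$ with $\|x\|\leq kn$, the probability that there is an abnormal path from $k\cD$ to $x+k\cD$ is at most $\eta$.
\end{lem}

\begin{proof}
Let $\xi_j$ be uniform on $U_j$, independently of each other and of the weights. Let $W_j=\xi_j+\dots+\xi_J$ and $W_{J+1}=0$. Then $W_j\in U_{j-1}$, and $W_j$ takes each value with probability at most $1/|U_j|$. Let $W=W_q$, and let $W'$ be an independent copy of $W$. We denote by $\mathbf E$ the average over these variables only.

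For every $z'\in x+k\cD$, the triangle inequality along the points $z'+W_j$ and Jensen's inequality give
$$\mathbf E\,R(z',z'+W)^+\leq Z':=\sum_{j=q}^J\bigg(\frac1{|U_{j+1}|}\sum_{b\in x+(k+1)\cD}\mathbf E\big[(R(b,b+\xi_j)^+)^p\big]\bigg)^{1/p}.$$
The variable $Z'$ does not depend on $z'$. By (\ref{eq:PR}) and the choice $p=2\Lambda$,
$$\EE Z'\leq\sum_{j=q}^J\bigg(\frac{|(k+1)\cD|}{|U_{j+1}|}\bigg)^{1/p}2^{-j}y\leq C(k)\,2^{-q/2}y.$$
In the same way, $\mathbf E\,R(z-W',z)^+\leq Z$ for all $z\in k\cD$, with the same bound on $\EE Z$. For $q$ large, $Z+Z'\leq\eps y/8$ with probability at least $1-\eta/2$.

Call a pair $b\in(k+1)\cD$, $b'\in x+(k+1)\cD$ bad if $R(b,b')<\min(y,a(b'-b))-\eps y/2$. For all $a\geq0$ we have $\min(y,a)-\eps y/2\leq a-\frac\eps4(a+y)$. By Lemma \ref{lem:extra}, each pair is thus bad with probability $o(1)$. There are at most $C(k,q)|U_q|^2$ pairs. So, with probability tending to one, at most $|U_q|^2/4$ of them are bad.

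Suppose that these two events occur, and let $z\in k\cD$, $z'\in x+k\cD$. By Markov's inequality, there are values of $W,W'$ such that $(z-W',z'+W)$ is not bad and $R(z-W',z)+R(z',z'+W)\leq\eps y/2$. Then
$$R(z,z')\geq\min\big(y,a(z'-z+W+W')\big)-\eps y.$$
Since $W+W'\in U_{q-2}$, no path from $z$ to $z'$ is abnormal.
\end{proof}

\begin{lem}
\label{lem:cut}
Let $K\geq1$ be a power of two, $K'=2^{\Lambda+2}K$ and $r=1+d\log_2K'$. Suppose that $\eps\leq1/(16r)$ and $2^{q-4}\geq r$, and that $N$ is large. Let $\pi$ be a path with no abnormal subpath, such that $R(\pi)\leq Ky$ and $\|\Delta\pi\|\leq Kn$. Then $[\Delta\pi/K']\in\cD$, and hence $\Delta\pi\in(K'+1)\cD$.
\end{lem}

\begin{proof}
View $\pi$ as a polygonal curve, with the excess time spread uniformly along each edge. By the Hobby--Rice theorem, any union of arcs can be divided, with $d$ new cuts, into two unions of arcs with the same total displacement. We do this $\log_2K'$ times, keeping each time the half with the smaller excess. We then drop the incomplete edges. We obtain at most $r$ subpaths $\pi_j$ such that
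$$\Big|\sum_j\Delta\pi_j-[\Delta\pi/K']\Big|\leq Cr,\qquad\sum_jR(\pi_j)\leq y/8+Cr.$$
None of them is abnormal, so there are $w_j\in U_{q-2}$ with
$$\sum_j\min\big(y,a(\Delta\pi_j+w_j)\big)\leq y/8+Cr+r\eps y\leq y/4.$$
No minimum in this sum can equal $y$. Let $w=\sum_jw_j\in U_2$ and $x=[\Delta\pi/K']+w$. By subadditivity, $a(x)\leq y/4+Cr\leq y/2$. By regularity,
$$\|x\|\leq2^{-\Lambda-2}n+CL+n(y/4)\leq\tfrac34n(y/2)+CL\leq n(y/2).$$
So $x\in U_1$, and $[\Delta\pi/K']=x-w\in\cD$.
\end{proof}

\subsection{Upper bound on the growth}
\label{sec:growth}

Let $M\geq2$ be a power of two. In the next two lemmas, the constants do not depend on $M$, although the threshold on $N$ does.

\begin{lem}
\label{lem:length}
For $N$ large, $n(My)\leq400Mn$.
\end{lem}

\begin{proof}
Choose $i$ such that $n=Ny/\EE P_i(y)$ or $n=\rho_{i'}(y)$. We write $\Gamma=\Gamma_i$ and $P=P_i$, and we work on $\Omega$.

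Let $\kappa>0$ be fixed, and suppose that $\Gamma$ contains $m_\kappa$ edge-disjoint subpaths with $\|\Delta\pi\|\geq\kappa n$. Summing (\ref{eq:star}) over these subpaths and the gaps between them, we get $m_\kappa\kappa n\leq CN+(2m_\kappa+1)A^2L^2$. So, for a constant $C_1$,
\begin{equation}
\label{eq:count}
m_\kappa\leq C_1N/(\kappa n).
\end{equation}
Fix a power of two $K\geq\max(1,32C_1)$, and let $K'$ be as in Lemma \ref{lem:cut}. Put $k=K'+3$, $\nu=2^{2(k+1)\Lambda}$ and $\eta=(4\nu)^{-2}$. We take $\eps$ small, depending on $M$, and then $q$ large, so that Lemmas \ref{lem:abnormal} and \ref{lem:cut} apply.

\emph{Step 1: we cut $\Gamma$ into segments.} Each segment $\pi$ starts where the previous one ends. It stops at the end of $\Gamma$, or as soon as one of the following holds:
\begin{center}
(a) $\pi$ has an abnormal subpath;\quad (b) $R(\pi)\geq y/2$;\quad (c) $\ell_{i'}(\Delta\pi)\geq2n$;\quad (d) $\|\Delta\pi\|\geq Kn$.
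\end{center}
Let $m$ be the number of segments. The form $\ell_{i'}$ increases by $N+o(N)$ along $\Gamma$, and by at most $3n$ along a segment. So $m\geq N/(4n)$. By (\ref{eq:count}), at most $m/8$ segments satisfy (d).

By Lemma \ref{lem:cut}, a segment which starts at $z$ stays in $z+(K'+2)\cD$. Let $E$ be a maximal subset of $k\cD$ such that the sets $b+U_1$, $b\in E$, are disjoint. Then $k\cD\subset E+\cD$, and $|E|\leq\nu$ by (\ref{eq:PR}). We can thus choose points $b_1=0$ and $b_{j+1}\in b_j+E$ such that the $j$-th segment starts in $b_j+\cD$, and so stays in $b_j+k\cD$.

The segments are edge-disjoint. By the BK inequality and Lemma \ref{lem:abnormal}, the probability that there are exactly $m$ segments, and that at least half of them satisfy (a), is at most $\nu^m2^m\eta^{m/2}=2^{-m}$. We discard these events, whose total probability is at most $Ce^{-c\sqrt N}$. Then at least $m/4$ segments satisfy (b) or (c), but not (a). At most $4P(y/4)/y$ segments satisfy (b), and by (\ref{eq:count}) at most $CN/n$ satisfy (c). Hence
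\begin{equation}
\label{eq:m}
m\leq16P(y/4)/y+CN/n.
\end{equation}

\emph{Step 2: $\EE P(y/4)\geq Ny/(100n)$.} This is clear if $n=Ny/\EE P(y)$. Suppose that $n=\rho_{i'}(y)$. For $q$ large, $|\ell_{i'}|<n$ on $U_{q-2}$. So a segment which satisfies (c) has $a(\Delta\pi+w)>y$ for all $w\in U_{q-2}$. If it does not satisfy (a), then $R(\pi)\geq(1-\eps)y$, and it satisfies (b). Thus at least $m/4$ segments satisfy (b), and $P(y/4)\geq Ny/(64n)$ with probability tending to one.

\emph{Step 3: $P$ decreases slowly.} Consider an optimal family for $P(y/4)$. The gap between two consecutive members has $R\leq-y/4$, since otherwise it would be better to merge them. On the other hand, every subpath of a segment has $R\geq-\eps y-C\geq-2\eps y$. So each gap contains at least $1/(16\eps)$ whole segments, and the family has at most $1+16\eps m$ members. We use the same family for $P(My)$. By (\ref{eq:m}), for $\eps$ small and $N$ large,
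$$P(My)\geq P(y/4)-My(1+16\eps m)\geq\frac12P(y/4)-\frac{Ny}{1000n}.$$
We take expectations. The discarded events contribute at most $CNe^{-c\sqrt N}$. With Step 2, we get $\EE P(My)\geq Ny/(400n)$, and the lemma follows from the definition of $n(My)$.
\end{proof}

\begin{lem}
\label{lem:volume}
For $N$ large and $i=1,2$, we have $|U^i(My)|\leq CM^d\,|U^i(y)|$.
\end{lem}

\begin{proof}
Let $x\in U^i(My)$. Then $a(x)\leq My$, and $\|x\|\leq400Mn$ by Lemma \ref{lem:length}. Let $K=C_2M$, where $C_2$ is a large power of two. Take $K'$ and $\eps$ as in Lemma \ref{lem:cut}, $k=K'+2$, $\eta=1/8$ and $q$ large. By Markov's inequality and Lemma \ref{lem:abnormal}, there is a configuration in $\Omega$ such that $R(0,x)\leq2My$, with no abnormal path from $k\cD$ to $k\cD\cup\{x\}$.

Follow the geodesic from $0$ to $x$ in this configuration, and suppose that it stays in $k\cD$ up to a vertex $z$. This first part has no abnormal subpath. The remaining part is not abnormal, so
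$$R(0,z)=R(0,x)-R(z,x)\leq2My+\eps y\leq Ky.$$
Applying (\ref{eq:star}) to both parts gives $\|z\|\leq CMn\leq Kn$. By Lemma \ref{lem:cut}, $[z/K']\in\cD$ and $z\in(K'+1)\cD$. So the next vertex also belongs to $k\cD$. By induction, $[x/K']\in\cD$. Therefore $|U^i(My)|\leq(K')^d|\cD|$, and we conclude with (\ref{eq:PR}).
\end{proof}

\subsection{End of the proof of Proposition \ref{prop:modulus}}

By Lemmas \ref{lem:length} and \ref{lem:volume}, we can fix $M$ such that, for $N$ large and every regular level $y$,
\begin{equation}
\label{eq:step}
\Phi(My)\leq CM^{2d+1}\Phi(y)\leq M^{2d+5/4}\Phi(y).
\end{equation}
Let $y_0$ minimise $\Phi(y)/y^\Lambda$ among the levels $y\leq N^{3\beta}$. By (\ref{eq:upper}), $y_0^{-\Lambda}\leq CN^{-3\beta\Lambda/2}\log N$. So $y_0\geq N^\beta$, and $y_0$ is regular.

Given a regular level $y_k\leq N^{\chi/3}/M$, let $y_{k+1}$ minimise $\Phi(y)/y^\Lambda$ among the levels $y\leq My_k$. Since $\Lambda>2d+5/4$, (\ref{eq:step}) shows that $y_{k+1}>y_k$. This level is regular, and
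$$\frac{\Phi(y_{k+1})}{\Phi(y_k)}\leq\Big(\frac{y_{k+1}}{y_k}\Big)^\Lambda M^{2d+5/4-\Lambda}\leq\Big(\frac{y_{k+1}}{y_k}\Big)^{2d+5/4}.$$
We finally reach a regular level $y>N^{\chi/3}/M$. By (\ref{eq:upper}) and (\ref{eq:lower}), and since $3\beta\Lambda/2=\chi/16$,
$$cy^{2d+3/2}\leq\Phi(y)\leq\Phi(y_0)\,y^{2d+5/4}\leq CN^{\chi/16}(\log N)\,y^{2d+5/4}.$$
This is impossible for $N$ large, because $y^{1/4}\geq cN^{\chi/12}$. So (\ref{eq:goal}) holds, and Proposition \ref{prop:modulus} is proved. \qed

\section{Absence of coexistence}
\label{sec:compet}

We may suppose that $\Xi_0$ contains both slow and fast sites. Constants may now depend on the rates and on the initial configuration. We fix $\eta\in(0,1/20]$ such that
$$1/\lambda_-\leq1-11\eta,$$
and a power of two $r_0$, large enough for all the estimates below.

\subsection{Good sites}

We say that a site $z$ is \emph{$r$-good} if
$$|T(a,b)-\mu(b-a)|\leq s^{2/3}\qquad\text{for all }s\geq r\text{ and all }a,b\in B(z,s).$$
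By Theorem \ref{thm:conc}, this fails with probability at most $C\exp(-r^c)$. A line of descent is not a typical path, so we need to know that \emph{every} long path meets good sites.

\begin{lem}
\label{lem:good}
The probability that there is a path from $0$ with $m$ edges which contains no $r_0$-good site is at most $C\exp(-m^c)$.
\end{lem}

\begin{proof}
For each power of two $r\geq r_0$, we tile $\ZZ^d$ with cubes of side $r$. For such a cube $Q$, let $Q^s$ be the set of sites at $\mu$-distance at most $sr$ from $Q$. Fix a large constant $\kappa$. We call $Q$ \emph{defective} if, for some $a,b\in Q^{10}$, the passage time from $a$ to $b$ inside $Q^\kappa$ differs from $\mu(b-a)$ by more than $r^{3/5}$. This depends only on the weights in $Q^\kappa$.

Suppose that the unrestricted times between the sites of $Q^{\kappa+1}$ are all within $r^{3/5}$ of their $\mu$-distances. Then the geodesics between the sites of $Q^{10}$ stay in $Q^\kappa$, and $Q$ is not defective. By Theorem \ref{thm:conc}, $Q$ is thus defective with probability at most $\exp(-r^c)$.

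If $Q$ is not defective, $z\in Q$ and $a,b\in B(z,r)$, a path from $a$ needs a time at least $8r$ to leave $Q^{10}$. So $T(a,b)$ is equal to the restricted time. Consequently, a site which is not $r_0$-good belongs to a defective cube.

Except with probability $C\exp(-m^c)$, no defective cube of side $r>m^{1/(d+2)}$ meets $\{|x|\leq m\}$. In that case, consider a path as in the statement. Since $\sum_{r\geq r_0}1/r<1$, there is a side $r\leq m^{1/(d+2)}$ such that at least $m/r$ of its sites lie in defective cubes of side $r$. So the path visits $k=\lceil m/r^{d+1}\rceil$ distinct defective cubes of this side.

Choose one site of the path in each of these cubes, and list these sites in the order of the path. The successive distances, starting from $0$, add up to at most $m$. So there are at most $(Cm/k)^{dk}\leq(Cr^{d+1})^{dk}$ possible lists. Among $k$ distinct cubes, at least $ck$ have independent states. The probability is therefore at most $(Cr^{d+1})^{dk}\exp(-ckr^c)\leq e^{-k}$. Since $k\geq m^{1/(d+2)}$, we conclude by summing over $r$.
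\end{proof}

\begin{lem}
\label{lem:ray}
If $z$ is $r_0$-good and $\mu(z)$ is large enough, then
$$T_0([z+s\hat z])\geq T_0(z)+(1-\eta/2)s\qquad\text{for all }s\geq r_0.$$
\end{lem}

\begin{proof}
Let $x=[z+s\hat z]$, and let $o\in\Xi_0$ satisfy $T_0(x)=T(o,x)$. For $\mu(z)$ large, $\mu(x-o)\geq s$. Put $s_k=s^{(5/4)^k}$, and let $K$ be the last index with $s_K\leq\mu(x-o)$. Follow the geodesic from $x$ to $o$. For $k\leq K$, let $x_k$ be its first vertex with $\mu(x-x_k)\geq s_k$, and let $x_{K+1}=o$.

The points $x,x_k,x_{k+1}$ lie in this order on a geodesic, and they belong to $B(z,3s_{k+1})$. Since $z$ is good,
$$\mu(x-x_k)+\mu(x_k-x_{k+1})\leq\mu(x-x_{k+1})+Cs_k^{5/6}.$$
We apply Proposition \ref{prop:modulus} with $\delta=Cs_k^{-1/6}$. The directions of $x-x_k$ and $x-x_{k+1}$ differ by at most $C(\log s_k)^{-c}$, and these bounds form a geometric series. So the direction of $x-x_0$ is within $C(\log r_0)^{-c}$ of that of $x-o$, which is itself within $C/\mu(z)$ of $\hat z$.

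Since $\mu(x-x_0)=s+O(1)$, we obtain $\mu(x_0-z)\leq\eta s/4$. Hence
$$T_0(x)\geq T_0(x_0)+T(x_0,x)\geq T_0(z)-T(x_0,z)+T(x_0,x)\geq T_0(z)+s-\eta s/4-2(3s)^{2/3},$$
which gives the result.
\end{proof}

\subsection{Openings}

Given a configuration, we say that a curve $\zeta:[0,\infty)\to\RR^d$ is \emph{$r$-safe} if it is $1$-Lipschitz for $\mu$ and
$$\mu(\zeta(s)-y)\geq(1-\eta)(s+r)\qquad\text{for all }s\geq0\text{ and all slow sites }y.$$
Let $r_1=|B(0,8\lambda_+r_0)|$. An empty site $z\neq0$ is an \emph{opening} if
\begin{itemize}
\item[(i)] the ray $s\mapsto z+s\hat z$ is $r_0$-safe;
\item[(ii)] $z$ is joined to a fast site by a path with at most $r_1$ edges and no slow site.
\end{itemize}
This is a property of the current configuration only, which will allow us to use the Markov property.

\begin{lem}
\label{lem:opening}
Use common weights. Let $z$ be an $r_0$-good site which ends up fast, with $\mu(z)$ large and $\sigma=\tau(z)-4r_0>0$. Then $z$ is an opening at time $\sigma$.
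\end{lem}

\begin{proof}
Let $y$ be slow at time $\sigma$. By (\ref{eq:tau}), $T_0(y)\leq T_0(z)-4r_0$. Suppose that $\mu(z+s\hat z-y)<(1-\eta)(s+r_0)$ for some $s\geq0$. If $s<r_0$, then $y\in B(z,3r_0)$, so $T(y,z)<4r_0$, which is impossible. If $s\geq r_0$, then $y\in B(z,3s)$ and
$$T_0([z+s\hat z])\leq T_0(y)+(1-\eta)s+r_0+C+(3s)^{2/3}<T_0(z)+(1-\eta/2)s.$$
This contradicts Lemma \ref{lem:ray}, so (i) holds.

Consider now the sites $z'$ of the line of descent of $z$ which are empty at time $\sigma$. They form a path from a neighbour of a fast site to $z$. Each of them satisfies $T(z',z)\leq\lambda_+(\tau(z)-\tau(z'))\leq4\lambda_+r_0$. Since $z$ is good, they belong to $B(z,8\lambda_+r_0)$. This proves (ii).
\end{proof}

\subsection{Lower bound on the probability of escape}

In this section the process starts from an arbitrary finite configuration, with independent weights. The constants do not depend on this configuration.

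For $r\geq r_0$, let $\cA(z,r)$ be the event that $z$ is $r$-good for the weights $t$. Let $\cB(z,r)$ be the following event for the weights $t'$: for all $\rho\geq r$, $a\in B(z,2\rho)$ and $b\in B(a,2\eta\rho)$, there is a path from $a$ to $b$ inside $B(a,3\eta\rho)$ whose $t'$-time is at most $\mu(b-a)+(3\rho)^{2/3}$. The event $\cB(z,r)$ is decreasing. It holds if $z$ is $r$-good for $t'$, because the geodesic from $a$ to $b$ then has no time to leave $B(a,3\eta\rho)$. So both events have probability at least $1-C\exp(-r^c)\geq1/2$.

\begin{lem}
\label{lem:run}
Suppose that $\cA(z,r)$ and $\cB(z,r)$ hold, and that $z$ is fast at time $1$. Let $\zeta$ be a curve from $z$ which is $r$-safe for the initial configuration. Then, for all $s\geq0$, the site $[\zeta(s)]$ is fast at time $(1-9\eta)(s+r)$.
\end{lem}

\begin{proof}
Let $\rho_k=(1+\eta)^kr$ and $z_k=[\zeta(\rho_k-r)]$. We show by induction that $z_k$ is fast at time $(1-10\eta)\rho_k$. This is true for $k=0$.

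Let $x\in B(z_k,3\eta\rho_k)$, and let $y$ be slow at time $0$. Then $\mu(x-y)\geq(1-4\eta)\rho_k-C$, and both sites belong to $B(z,4\mu(x-y))$. By $\cA(z,r)$, we get $T(y,x)\geq(1-5\eta)\rho_k$. So $B(z_k,3\eta\rho_k)$ contains no slow site before time $(1-5\eta)\rho_k$.

Let $\rho_k\leq s+r\leq\rho_{k+1}$. The event $\cB(z,r)$ provides a path inside this ball, from $z_k$ to $[\zeta(s)]$, which fast types cross in a time at most
$$\big(\eta\rho_k+C+(3\rho_k)^{2/3}\big)/\lambda_-\leq(1-10\eta)\eta\rho_k.$$
Now $(1-10\eta)\rho_{k+1}\leq(1-9\eta)\rho_k<(1-5\eta)\rho_k$. So the sites of this path are infected one after the other before they can be slow, and they are all fast at time $(1-10\eta)\rho_{k+1}$. This proves both the induction step and the lemma.
\end{proof}

\begin{lem}
\label{lem:escape}
There is $p_0>0$ such that, if $z$ is an opening at time $0$, then with probability at least $p_0$ the site $[z+s\hat z]$ is fast at time $(1-9\eta)(s+r_0)$ for all $s\geq0$.
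\end{lem}

\begin{proof}
Let $\pi$ be the path given by (ii), and $\eps=1/(8d(r_1+1))$. With probability at least $1/4$, the event $\cA(z,r_0)$ holds and $t(e)>\eps$ for every edge which touches $\pi$. Independently, by the FKG inequality, with probability at least $c$ the event $\cB(z,r_0)$ holds and the $t'$-time of $\pi$ is less than $\eps$. When all this occurs, $z$ is fast at time $\eps$, and Lemma \ref{lem:run} applies to the ray.
\end{proof}

We say that a fast site $z$ has \emph{lead} $r$ if $\mu(z)\geq\mu(y)+r$ for every slow site $y$.

\begin{lem}
\label{lem:encircle}
There is a constant $C_3$ with the following property. If a fast site $z$ has lead $r\geq r_0$ at time $0$, then with probability at least $1-C\exp(-r^c)$, every site $x$ with $\mu(x)\geq C_3\mu(z)$ ends up fast.
\end{lem}

\begin{proof}
Consider the spirals $\zeta(s)=(\mu(z)+(1-\eta)s)\,u(s)$, where $u(s)$ starts from $\hat z$ and moves on the unit sphere of $\mu$, at speed at most $\eta/(\mu(z)+s)$. They are all $r$-safe. By the time $\mu(\zeta(s))$ reaches $C_3\mu(z)$, the point $u(s)$ can travel a distance $\eta\log C_3$. Since $d\geq2$, any two points of the sphere are joined inside it by a curve of bounded length. So, for $C_3$ large, every $x$ with $\mu(x)\geq C_3\mu(z)$ lies on one of these spirals. We conclude with Lemma \ref{lem:run}, whose hypothesis does not depend on the curve.
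\end{proof}

\subsection{End of the proof of Theorem \ref{thm:main}}

We use common weights. Lemmas \ref{lem:escape} and \ref{lem:encircle} concern only the law of the process, so they apply at the stopping times of its natural filtration.

Let $n$ be large and $m=\lceil n^{4/5}\rceil$. Let $\cG_n$ be the event that the origin is $n$-good, and that every path with $m$ edges starting in $B(0,n^2)$ has passage time at most $C_4m$ and contains an $r_0$-good site. By (\ref{eq:paths}) and Lemma \ref{lem:good}, $\PP[\cG_n]\geq1-C\exp(-n^c)$ for a suitable $C_4$. On $\cG_n$, we have $|T_0(x)-\mu(x)|\leq C+\max(n,\mu(x))^{2/3}$ for all $x$. By (\ref{eq:tau}), at any time $s\in[n,3n]$,
\begin{equation}
\label{eq:front}
\begin{aligned}
&\mu(x)\leq s+Cn^{2/3}\ \text{ if $x$ is slow},\qquad \mu(x)\leq Cn\ \text{ if $x$ is infected},\\
&\mu(x)\geq s-Cn^{2/3}\ \text{ if $x$ is empty}.
\end{aligned}
\end{equation}

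Let $\sigma_1$ be the first time, from $n$ on, at which there is an opening. Let $\sigma_{k+1}$ be the first such time from $\sigma_k+m$ on. At time $\sigma_k$ we choose an opening $z_k$ by a deterministic rule. We say that the $k$-th trial \emph{succeeds} if $[z_k+m\hat z_k]$ is fast at time $\sigma_k+(1-8\eta)m$. Its outcome is known before $\sigma_{k+1}$. By Lemma \ref{lem:escape} and the strong Markov property,
\begin{equation}
\label{eq:trials}
\PP[\sigma_K<\infty\text{ and the first $K$ trials fail}]\leq(1-p_0)^K.
\end{equation}

Suppose that $\cG_n$ holds, and that some fast site is infected after time $3n$. Up to time $3n$, its line of descent stays in $B(0,n^2)$, and covers any $m$ consecutive edges in a time at most $C_4m$. So every subinterval of $[n,5n/2]$ of length $2C_4m$ contains the infection time of an $r_0$-good site of this line. By Lemma \ref{lem:opening}, every subinterval of $[n,2n]$ of length $2C_4m$ contains a time at which there is an opening. Hence $\sigma_K\leq2n$ for $K=\lfloor cn^{1/5}\rfloor$.

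By (\ref{eq:trials}), outside an event of probability $C\exp(-n^c)$, one of these trials succeeds. By (\ref{eq:front}), it produces before time $3n$ a fast site with lead
$$8\eta m-Cn^{2/3}\geq n^{3/4}.$$
We apply Lemma \ref{lem:encircle} at the first time when some fast site $z$ has lead $n^{3/4}$. On the events above, this time is at most $3n$, so $\mu(z)\leq Cn$. Outside another event of probability $C\exp(-n^c)$, all the sites which ever become slow thus belong to $B(0,Cn)$. On $\cG_n$, they are all infected by time $C_5n$, for some constant $C_5\geq3$. We have proved that
$$\PP\big[\text{a slow site and a fast site are both infected after time }C_5n\big]\leq C\exp(-n^c).$$
Since only finitely many sites are infected in a finite time, Theorem \ref{thm:main} follows. \qed

\begin{proof}[Proof of Corollary \ref{cor:multi}]
We argue by induction on the number of distinct rates. If there are infinitely many slow sites, then by Theorem \ref{thm:main} there are finitely many fast ones. Otherwise, since every site is eventually infected, there is an integer time at which no slow site has an empty neighbour. Giving the slow sites a fast type at such a time does not change the later evolution. We conclude by the Markov property and the induction hypothesis.
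\end{proof}

\begin{thebibliography}{99}

\bibitem{Ale} K.~S. Alexander. Approximation of subadditive functions and convergence rates in limiting-shape results. \emph{Ann. Probab.} 25 (1997).

\bibitem{AEK} G. Amir, D. Elboim and G. Kozma. No coexistence in the two-type Richardson model when one side is stronger than the other. arXiv:2611.30382 (2026).

\bibitem{AGH} R. Arratia, S. Garibaldi and A.~W. Hales. The van den Berg--Kesten--Reimer operator and inequality for infinite spaces. \emph{Bernoulli} 24 (2018).

\bibitem{BK} J. van den Berg and H. Kesten. Inequalities with applications to percolation and reliability. \emph{J. Appl. Probab.} 22 (1985).

\bibitem{Bur} D. Burago. Periodic metrics. In \emph{Representation theory and dynamical systems}, Adv. Soviet Math. 9 (1992).

\bibitem{DHS} M. Damron, J. Hanson and P. Sosoe. Subdiffusive concentration in first-passage percolation. \emph{Electron. J. Probab.} 19 (2014).

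\bibitem{GM05} O. Garet and R. Marchand. Coexistence in two-type first-passage percolation models. \emph{Ann. Appl. Probab.} 15 (2005).

\bibitem{GM08} O. Garet and R. Marchand. First-passage competition with different speeds: positive density for both species is impossible. \emph{Electron. J. Probab.} 13 (2008).

\bibitem{GRR} A.~M. Garsia, E. Rodemich and H. Rumsey. A real variable lemma and the continuity of paths of some Gaussian processes. \emph{Indiana Univ. Math. J.} 20 (1970).

\bibitem{HP98} O. H\"aggstr\"om and R. Pemantle. First passage percolation and a model for competing spatial growth. \emph{J. Appl. Probab.} 35 (1998).

\bibitem{HP00} O. H\"aggstr\"om and R. Pemantle. Absence of mutual unbounded growth for almost all parameter values in the two-type Richardson model. \emph{Stochastic Process. Appl.} 90 (2000).

\bibitem{HR} C.~R. Hobby and J.~R. Rice. A moment problem in $L_1$ approximation. \emph{Proc. Amer. Math. Soc.} 16 (1965).

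\bibitem{Hof} C. Hoffman. Coexistence for Richardson type competing spatial growth models. \emph{Ann. Appl. Probab.} 15 (2005).

\bibitem{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities I. \emph{J. Multivariate Anal.} 10 (1980).

\bibitem{Kes} H. Kesten. On the speed of convergence in first-passage percolation. \emph{Ann. Appl. Probab.} 3 (1993).

\bibitem{Leh} J. Lehec. Representation formula for the entropy and functional inequalities. \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} 49 (2013). arXiv:1006.3028.

\bibitem{LV} L. Lov\'asz and S. Vempala. The geometry of logconcave functions and sampling algorithms. \emph{Random Structures Algorithms} 30 (2007).

\bibitem{New} C.~M. Newman. A surface view of first-passage percolation. In \emph{Proceedings of the ICM (Z\"urich, 1994)}, Birkh\"auser (1995).

\bibitem{OAI} OpenAI. Strict convexity and differentiability of the planar exponential first-passage limit shape. Preprint, github.com/openai/math (2026).

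\bibitem{PV} G. Paouris and P. Valettas. A Gaussian small deviation inequality for convex functions. \emph{Ann. Probab.} 46 (2018).

\bibitem{RT} R. Rossignol and M. Th\'eret. Lower large deviations for the maximal flow through tilted cylinders in two-dimensional first passage percolation. arXiv:0912.3601 (2009).

\bibitem{TV} T. Tao and V. Vu. \emph{Additive combinatorics}. Cambridge University Press (2006).

\end{thebibliography}

\end{document}
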